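\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{observation}[thm]{Observation}
\newcommand{\One}{\mathds{1}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ent}{Ent}

\begin{document}
\title[Relaxation and persistence]{Relaxation and persistence in stationary kinetically constrained models}
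\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cancrini, Martinelli, Roberto and Toninelli showed that the spectral gap of a kinetically constrained model controls the decay of its persistence function. We prove the converse, for every model on every graph: if $\lambda(q)$ is the smallest decay rate of the persistence function of a site at vacancy density $q$, then the gap is at least $\int_0^q\lambda(s)\,ds/s$. We use this to find exact Arrhenius laws for general models on $\zz^d$. Suppose that $m$ is the least number of vacancies with which a cluster can travel to infinity. Then the relaxation time, the persistence time and the mean emptying time are all of order $q^{-m}$ if some such cluster can move in three independent directions, and of order $q^{-m}\log(1/q)$ if the best one can move in two. We also describe the logarithmic Sobolev constant of every finite model in terms of persistence.
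\end{abstract}

\maketitle

\section{Introduction and results}

In \cite{Sh}, Shapira studies two time scales of the Fredrickson-Andersen one spin facilitated model (FA1f): the inverse spectral gap, and the time over which the persistence function decays. He estimates each of them, and finds the same power of the vacancy density. We will see that a comparison of this kind holds for every kinetically constrained model (KCM). We then use it to determine both time scales for a large class of models. For background on KCM see \cite{CMRT,HT}.

Let $V$ be a finite or countable set of sites. We identify a configuration with its set $S\subseteq V$ of empty sites. Each site $x$ has a \emph{constraint} $c_x(S)\in[0,1]$, which is nondecreasing in $S$ and depends on a uniformly bounded number of sites, not including $x$. At rate $c_x$ the site is resampled, becoming empty with probability $q$ and occupied with probability $p=1-q$. The corresponding product measure $\mu_q$ is reversible, and $\pp_q,\ee_q$ refer to the process started from it. The spectral gap is denoted $\gap(q)$.

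The standard examples have $V=\zz^d$ and come from an \emph{update family} $\mathcal U$. This is a finite collection of finite nonempty subsets of $\zz^d\setminus\{0\}$, called rules. Then $c_x(S)=1$ if $x+U\subseteq S$ for some $U\in\mathcal U$, and $c_x(S)=0$ otherwise. The \emph{range} $r$ is the largest supremum norm of an element of a rule.

Our first result concerns all KCM. For a finite nonempty $A\subseteq V$, let $\tau_A$ be the first time at which some site of $A$ is empty. Set
\[
\lambda_A(q)=-\lim_{t\to\infty}\frac1t\log\pp_q(\tau_A>t),\qquad
\lambda(q)=\inf_{x\in V}\lambda_{\{x\}}(q).
\]
On $\zz^d$, $\lambda$ is the decay rate of the persistence function $\pp_q(\tau_0>t)$. It is well known that $\lambda\ge q\gap$, see \cite[Theorem 3.6]{CMRT} and \cite[Section 2.2]{MMT}. The converse asks whether a model in which every single site flips quickly can still have a slow collective mode. On $\zz^d$ there is a qualitative answer, which passes through bootstrap percolation \cite{Ha}. To our knowledge, quantitative answers exist only for particular models, such as East \cite{CFM} and FA1f \cite{Sh}.

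\begin{thm}\label{thm:gap}
For every KCM the function $s\mapsto\lambda(s)/s$ is nondecreasing, and for all $q\in(0,1)$
\[
\int_0^q\frac{\lambda(s)}{s}\,ds\;\le\;\gap(q)\;\le\;\frac{\lambda(q)}{q}.
\]
For an update family on $\zz^d$ in which every rule has at least two sites, the upper bound improves to
\[
\gap(q)\le5(4r+1)^d\,\lambda(q).
\]
\end{thm}

The lower bound involves neither the geometry nor the range. The last assertion covers all critical and subcritical families, since a rule with one site makes a family supercritical.

\begin{rem}
The theorem gives $\gap(q)\ge\varepsilon\lambda((1-\varepsilon)q)$ for all $\varepsilon\in(0,1)$. For most $q$ the density need not be changed. Assume that $\lambda$ does not vanish, and let $I(q)$ be the integral in the theorem. Since $\lambda(s)\le s$, we have $I(q)\le q$. The set $E$ of those $q\le1/2$ for which $\lambda>I\log^2I$ therefore satisfies
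\[
\int_E\frac{dq}{q}\le\int_0^{1/2}\frac{dI}{I\log^2I}<\infty .
\]
For all other $q\le 1/2$ we get $\lambda\le\gap\cdot\,(2+\log(1/\gap))^2$.
\end{rem}

The second result is about models on $\zz^d$ whose time scales diverge polynomially in $1/q$, that is, according to an Arrhenius law. In two dimensions these are the supercritical unrooted families, for which the universality theory of \cite{MMT,MaMT} gives $q^{-\Theta(1)}$. For FA1f the exponent was found in \cite{CMRT,Sh}. For a general family it can be read off from two integers.

Let $\G_k$ be the graph whose vertices are the subsets of $\zz^d$ with at most $k$ elements, where $S$ is joined to $S\cup\{x\}$ if $x\notin S$ and $c_x(S)=1$. The \emph{barrier} $m$ is the least $k$ for which $\G_k$ has an infinite connected component, and $m=\infty$ if there is none. The vertices of the infinite components of $\G_m$ are called \emph{droplets}. For such a component $K$, let
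\[
\Gamma_K=\{v\in\zz^d:K+v=K\}
\]
be the group of displacements which its droplets can perform. The \emph{rank} $\rho$ of the family is the largest rank of a group $\Gamma_K$. We will see that $1\le\rho\le d$.

\begin{thm}\label{thm:arrhenius}
Consider an update family on $\zz^d$, and let $T(q)$ be any of the three quantities $1/\gap(q)$, $1/\lambda(q)$ and $\ee_q(\tau_0)$. If $m<\infty$, there are positive constants $c,C$ such that for small $q$
\begin{alignat*}{2}
c\,q^{-m}&\le T(q)\le C\,q^{-m}&&\rho\ge3,\\
c\,q^{-m}\log(1/q)&\le T(q)\le C\,q^{-m}\log(1/q)\qquad&&\rho=2,\\
q^{-m-c}&\le T(q)\le C\,q^{-4m}&&\rho=1.
\end{alignat*}
If $m=\infty$, then $T(q)$ grows faster than any power of $1/q$.
\end{thm}

For FA1f, $m=2$ and $\rho=d$. The theorem thus contains the scaling found in \cite{Sh} for $d\ge2$, and the logarithmic correction to the gap conjectured in \cite[Remark 1.4]{Sh}. As another example, take the two spin facilitated model. On the triangular lattice $m=3$ and $\rho=2$, so $T$ is of order $q^{-3}\log(1/q)$. On the face centered cubic lattice $m=\rho=3$, so $T$ is of order $q^{-3}$.

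For the third result let $V$ be finite. Let $T_{\mathrm{LS}}(q)$ be the inverse logarithmic Sobolev constant, i.e., the least $T$ such that $\ent_{\mu_q}(f^2)\le T\D_q(f)$ for all $f$, where $\D_q$ is the Dirichlet form. For FA1f such inequalities are studied in \cite{HMT}. We show that in any KCM the only obstruction is a large set of sites which stays occupied for a long time.

\begin{thm}\label{thm:lsi}
Consider a KCM on a finite set, and let $\Theta(q)=\max_{A\neq\emptyset}|A|/\lambda_A(q)$. Then for $0<s<q<1$,
\[
q\,\Theta(q)\le T_{\mathrm{LS}}(q)\le\frac{\log(p/q)}{p-q}\cdot\frac{s}{q-s}\,\Theta(s),
\]
where the first fraction equals $2$ when $q=1/2$.
\end{thm}

All three theorems rest on Proposition \ref{prop:decomposition}. It splits an arbitrary function into pieces which, except for one, keep some site occupied. The splitting preserves the norm and does not increase the Dirichlet form, at the price of lowering the density. The underlying coupling of two densities is the one behind the field dynamics of Chen, Feng, Yin and Zhang \cite{CFYZ} and the negative fields localization of Chen and Eldan \cite{CE}. The test function in Section \ref{sec:lower} extends the cluster count of \cite{Sh}, combined with the logarithmic profile used there for $\ee_q(\tau_0)$.

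\begin{rem}
Two questions are not settled here. When $\rho=1$ we show that the exponent is larger than $m$, but we do not identify it. Also, Theorem \ref{thm:gap} concerns the tail of $\tau_0$. Outside the setting of Theorem \ref{thm:arrhenius} it does not bound the relaxation time by the mean of $\tau_0$.
\end{rem}

\section{Notation}

We collect some notation, and the known results that will be used.
\begin{itemize}
\item All functions of the configuration are local. We write $\partial_xf(S)=f(S\cup\{x\})-f(S\setminus\{x\})$, so that
\[
\D_q(f)=qp\sum_{x\in V}\mu_q\big(c_x(\partial_xf)^2\big),\qquad
\gap(q)=\inf_f\frac{\D_q(f)}{\var_q(f)} .
\]
The norm of $L^2(\mu_q)$ is $\norm\cdot$.
\item A function is \emph{pinned on $A$} if it vanishes whenever $S\cap A\neq\emptyset$. Then
\begin{equation}\label{eq:lambda}
\lambda_A(q)=\inf\big\{\D_q(f)/\mu_q(f^2):f\neq0\text{ is pinned on }A\big\},
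\end{equation}
and $\pp_q(\tau_A>t)\le e^{-\lambda_A(q)t}$ for all $t$. The tail bound in terms of this infimum is \cite[Theorem 2]{AdP}. The rate is exact since, by the spectral theorem for the killed process and Jensen's inequality, $\norm f_\infty^2\pp_q(\tau_A>t)\ge e^{-t\D_q(f)}$ for pinned $f$ with $\norm f=1$.
\item By \cite[Proposition 4.7]{Sh2} (see also \cite[Section 4.2]{Sh}), every $f$ pinned on $\{x\}$ satisfies
\begin{equation}\label{eq:mean}
\mu_q(f)^2\le\ee_q(\tau_x)\,\D_q(f).
\end{equation}
\item The gap of FA1f on $\zz$ at vacancy density $\pi$ is at least a constant times $\pi^3$ \cite[Theorem 6.4]{CMRT}.
\item For $h:\zz^\rho\to\rr$ and $n\in\zz^\rho$,
\begin{equation}\label{eq:resistance}
(h(n)-h(0))^2\le\mathcal R(n)\sum_{a\sim b}(h(a)-h(b))^2,
\end{equation}
where the effective resistance $\mathcal R(n)$ is bounded if $\rho\ge3$, and is at most $C\log(2+|n|)$ if $\rho=2$ \cite[Chapter 2]{LP}.
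\item Distances in $\zz^d$ are in the supremum norm. A set $S'$ is \emph{within $\ell$ of $S$} if $S'\subseteq S+[-\ell,\ell]^d$. An \emph{$L$-split} of $S$ is a partition into two nonempty parts at distance greater than $L$. A set with at most $k+1$ elements and diameter greater than $kL$ has an $L$-split.
\end{itemize}
The letters $c,C$ stand for positive constants which depend only on the update family and may change from line to line.

\section{Proof of Theorem \ref{thm:gap}}

\subsection{Lower bound}

Fix $0<s<q<1$, and let
\[
\theta=\frac{1-q}{1-s},\qquad\kappa=\frac{q-s}{1-q},\qquad\text{so that }\ \theta(1+\kappa)=1.
\]

\begin{defn}
For a site $x$ define
\[
Q_xf(S)=\theta f(S)+(1-\theta)f(S\cup\{x\}),\qquad
P_xf(S)=\sqrt\kappa\,\theta\,\One_{x\notin S}\,\partial_xf(S).
\]
For a finite, possibly empty, set $A\subseteq V$ let
\[
f_A=\prod_{x\in A}P_x\prod_{x\notin A}Q_x\,f .
\]
\end{defn}

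Operators at different sites commute. If $f$ does not depend on $x$, then $Q_xf=f$ and $P_xf=0$. Hence $f_A$ is well defined, and it is nonzero for finitely many $A$ only.

\begin{claim}\label{claim:weight}
If $a\ge0$ is nondecreasing in $S$, then for every $h$
\[
\mu_q(ah^2)\ge\sum_A\mu_s(a\,h_A^2),
\]
with equality if $a$ is constant.
\end{claim}

\begin{proof}
Fix a site $x$ and the configuration outside it. Let $a_0,h_0$ be the values of $a,h$ when $x$ is empty, and $a_1,h_1$ the values when it is occupied. Using $\kappa\theta^2=\theta(1-\theta)$, $(1-s)\theta=p$ and $(1-s)(1-\theta)=q-s$, we find
\begin{align*}
qa_0h_0^2+pa_1h_1^2={}&sa_0h_0^2+(1-s)a_1\big(\theta h_1+(1-\theta)h_0\big)^2\\
&+(1-s)a_1\kappa\theta^2(h_0-h_1)^2+(q-s)(a_0-a_1)h_0^2 .
\end{align*}
The last term is nonnegative, and it vanishes if $a$ is constant. So the average of $ah^2$ over the site $x$ at density $q$ is at least the average of $a(Q_xh)^2+a(P_xh)^2$ over $x$ at density $s$. Both new terms have the form $a$ times a square. We can therefore repeat this step, one site at a time, for all sites on which $a$ or $h$ depends.
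\end{proof}

\begin{prop}\label{prop:decomposition}
The functions $f_A$ have the following properties.
\begin{enumerate}
\item $f_A$ is pinned on $A$. If $f$ is pinned on $\{x\}$, then so is every $f_A$.
\item $\sum_A\mu_s(f_A^2)=\mu_q(f^2)$.
\item $\sum_A\D_s(f_A)/s\le\D_q(f)/q$.
\item $\mu_s(f_\emptyset)=\mu_q(f)$ and $\var_s(f_\emptyset)\le\frac sq\var_q(f)$.
\item For every site $x$,
\[
\sum_{A\ni x}\mu_s(f_A^2)=(q-s)\theta\,\mu_q\big((\partial_xf)^2\big),\qquad
\mu_s(f_{\{x\}})^2=(q-s)p\,\mu_q(\partial_xf)^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
When $x\in S$ we have $P_xf(S)=0$ and $Q_xf(S)=f(S)$, which gives (1). Property (2) is Claim \ref{claim:weight} with $a=1$.

For (3), fix $x$ and let $h=\partial_xf$. It does not depend on $x$, so $h_A=0$ if $x\in A$. Since $\partial_xQ_x=\theta\partial_x$, for $x\notin A$ we have
\begin{equation}\label{eq:commute}
\partial_xf_A=\theta h_A,\qquad f_{A\cup\{x\}}=\sqrt\kappa\,\theta\,\One_{x\notin S}\,h_A,\qquad
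\partial_xf_{A\cup\{x\}}=-\sqrt\kappa\,\theta h_A .
\end{equation}
Note that $(1-s)\theta^2(1+\kappa)=p$. By Claim \ref{claim:weight} with $a=c_x$,
\[
(1-s)\sum_A\mu_s\big(c_x(\partial_xf_A)^2\big)=p\sum_A\mu_s(c_xh_A^2)\le p\,\mu_q\big(c_x(\partial_xf)^2\big).
\]
Summing over $x$ gives (3).

For (4), expand $f$ in the orthogonal basis $\chi^q_B=\prod_{x\in B}(\One_{x\in S}-q)$. As $Q_x(\One_{x\in S}-q)=\theta(\One_{x\in S}-s)$, the map $f\mapsto f_\emptyset$ sends $\chi_B^q$ to $\theta^{|B|}\chi_B^s$. It thus fixes the constant term, and it multiplies the squared norm of the term $B$ by
\[
\Big(\frac{\theta^2s(1-s)}{qp}\Big)^{|B|}=\Big(\frac{\theta s}{q}\Big)^{|B|}.
\]

Finally, (5) follows from the middle identity in \eqref{eq:commute}, by applying (2) and (4) to $h$.
\end{proof}

We now prove the lower bound. Let $\phi(s)=\lambda(s)/s$. If $f$ is pinned on $\{x\}$, properties (1)--(3) and equation \eqref{eq:lambda} give
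\[
\D_q(f)/q\ge\phi(s)\sum_A\mu_s(f_A^2)=\phi(s)\mu_q(f^2).
\]
Hence $\phi(q)\ge\phi(s)$.

For a general $f$, each $f_A$ with $A\neq\emptyset$ is pinned on some site. By (2) and (4), the squared norms of these functions add up to $\var_q(f)-\var_s(f_\emptyset)$. Therefore
\begin{equation}\label{eq:step}
\frac{\D_q(f)}q-\frac{\D_s(f_\emptyset)}s\ge\phi(s)\big(\var_q(f)-\var_s(f_\emptyset)\big).
\end{equation}

We iterate this inequality along the densities $s_i=iq/n$, $1\le i\le n$. Let $f^{(n)}=f$, and let $f^{(i)}=(f^{(i+1)})_\emptyset$, defined with the pair $s_i<s_{i+1}$. Write $W_i=\var_{s_i}(f^{(i)})$, $\phi_i=\phi(s_i)$ and $\phi_0=0$. By (4), $W_i\le\frac inW_n$. Adding up \eqref{eq:step} and summing by parts,
\begin{align*}
\frac{\D_q(f)}q&\ge\sum_{i=1}^{n-1}\phi_i(W_{i+1}-W_i)=\sum_{i=1}^{n-1}(\phi_i-\phi_{i-1})(W_n-W_i)\\
&\ge W_n\sum_{i=1}^{n-1}(\phi_i-\phi_{i-1})\Big(1-\frac in\Big)=\frac{\var_q(f)}n\sum_{i=1}^{n-1}\phi_i .
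\end{align*}
Letting $n\to\infty$ yields $\D_q(f)\ge\var_q(f)\int_0^q\phi(s)\,ds$. \qed

\subsection{Upper bound}

If $f$ is pinned on a site, then $\mu_q(f)^2\le p\,\mu_q(f^2)$ by the Cauchy-Schwarz inequality. So $\var_q(f)\ge q\mu_q(f^2)$, which gives the known bound $\gap\le\lambda/q$.

Now assume that all rules have at least two sites. Let $B=[-2r,2r]^d\cap\zz^d$ and $N=|B|$.

\begin{claim}\label{claim:box}
$\gap(q)\le\lambda_B(q)$.
\end{claim}

\begin{proof}
Let $g$ be pinned on $B$, and set $f(S)=(\One_{0\in S}-q)\,g(S\setminus\{0\})$. Then $\mu_q(f)=0$ and $\mu_q(f^2)=q\mu_q(g^2)$. Also $c_0\partial_0f=0$, since $c_0=1$ requires an empty site in $B\setminus\{0\}$.

If $y\neq0$ and $\partial_yf(S)\neq0$, then $S\cap B\subseteq\{0,y\}$. A translated rule $y+U$ which contains $0$ is a subset of $B\setminus\{y\}$ with at least two sites, so it is not contained in $S$. Thus $c_y(S)=c_y(S\setminus\{0\})$, and
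\[
\mu_q\big(c_y(\partial_yf)^2\big)=q\,\mu_q\big(c_y(\partial_yg)^2\big).
\]
Hence $\D_q(f)\le q\D_q(g)$.
\end{proof}

Take $\lambda'>\lambda(q)$, and suppose that $\gap(q)>5N\lambda'$. Choose $g\ne0$ pinned on $\{0\}$ with $\D_q(g)\le\lambda'\mu_q(g^2)$. Replacing $g$ by a multiple of $|g|$, we may assume that $g\ge0$ and $\mu_q(g)=1$. Then $\var_q(g)\le\mu_q(g^2)/(5N)$, so $\var_q(g)\le1/(4N)$ and $\mu_q(g^2)\le5/4$.

The function $G(S)=\min_{x\in B}g(S-x)$ is pinned on $B$, and
\[
\norm{G-1}^2\le N\var_q(g)\le\tfrac14,\qquad\D_q(G)\le N\D_q(g)\le\tfrac54N\lambda' .
\]
Hence $\mu_q(G^2)\ge1/4$ and $\lambda_B(q)\le5N\lambda'$, contradicting Claim \ref{claim:box}. \qed

\section{Proof of Theorem \ref{thm:arrhenius}}

Assume that $m<\infty$. The case $m=\infty$ is treated at the end of the section. We first need some geometry of the graphs $\G_k$. They have bounded degrees, and $\G_1$ has no edges, so $m\ge2$.

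\begin{observation}\label{obs:split}
Let $S_1\cup S_2$ be a $2r$-split of a vertex of $\G_k$. A translated rule which is contained in $S_1\cup S_2$ lies in one of the parts, and the site that it facilitates is not in the other part. Every step in $\G_k$ is therefore a step of one part, and leaves that part nonempty. So as long as the parts stay at distance greater than $2r$, each of them follows a path in $\G_{k-1}$.
\end{observation}

\begin{lem}\label{lem:confinement}
There is a constant $\ell$ with the following properties. For $k\le m$, any two sets in the same finite component of $\G_k$ are within $\ell$ of each other. Every droplet has diameter at most $\ell$.
\end{lem}

\begin{proof}
We find a constant $\ell_k$ for $\G_k$ by induction, starting from $\ell_1=0$. Let $2\le k\le m$, so that all components of $\G_{k-1}$ are finite. Suppose that a vertex $S$ of $\G_k$ has a $(2\ell_{k-1}+2r)$-split. By Observation \ref{obs:split}, along any path from $S$ each part stays within $\ell_{k-1}$ of its initial position, and the parts stay at distance greater than $2r$. So the component of $S$ is finite, and all its members are within $\ell_{k-1}$ of $S$.

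The other vertices, which include all droplets when $k=m$, have bounded diameter. Up to translation there are finitely many of them, so $\ell_k$ can be chosen to cover those whose component is finite.
\end{proof}

In particular there are finitely many droplets up to translation. If $D$ and $D+v$ are in the same component $K$, then $v\in\Gamma_K$. So $\Gamma_K$ acts on $K$ with finitely many orbits. It follows that $\rho\ge1$, and that a ball of radius $j\ge1$ contains at most $Cj^\rho$ members of $K$.

\subsection{Upper bound}

We will show that for small $q$
\begin{equation}\label{eq:lambdalower}
\frac1{\lambda(q)}\le\begin{cases}Cq^{-m}&\rho\ge3,\\ Cq^{-m}\log(1/q)&\rho=2,\\ Cq^{-4m}&\rho=1.\end{cases}
\end{equation}
The same bounds then hold for $\ee_q(\tau_0)\le1/\lambda(q)$. They also hold for $1/\gap(q)$, since Theorem \ref{thm:gap} gives $\gap(q)\ge\lambda(q/2)$.

Fix $g$ pinned on $\{0\}$, and for a finite set $B$ write $g^B(S)=g(S\cup B)$. The idea is to add a droplet to the configuration far away, and to bring it to the origin, where it makes $g$ vanish. If $B$ and $B\cup\{x\}$ are adjacent in $\G_k$, then $c_x=1$ on the event $\{B\subseteq S\}$, so
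\begin{equation}\label{eq:edge}
\norm{g^{B\cup\{x\}}-g^B}^2\le q^{-|B|}\mu_q\big(\One_{B\subseteq S}(\partial_xg)^2\big)\le q^{1-k}\mu_q\big(c_x(\partial_xg)^2\big).
\end{equation}

Choose a component $K$ whose group $\Gamma=\Gamma_K$ has rank $\rho$, and a basis $v_1,\dots,v_\rho$ of $\Gamma$. After a translation, $K$ contains a droplet $D$ with $0\in D$. Note that $g^D=0$.

\begin{prop}\label{prop:transport}
For $n\in\zz^\rho$ and $v=\sum_in_iv_i$,
\[
\norm{g^{D+v}}^2\le C\,\mathcal R(n)\,q^{-m}\D_q(g).
\]
\end{prop}

\begin{proof}
For each $i$ fix a path in $K$ from $D$ to $D+v_i$, and translate it by all elements of $\Gamma$. Each site is flipped a bounded number of times in total along these paths. By \eqref{eq:edge},
\[
\sum_{w\in\Gamma}\sum_{i=1}^\rho\norm{g^{D+w+v_i}-g^{D+w}}^2\le Cq^{-m}\D_q(g).
\]
Now apply \eqref{eq:resistance} to $w\mapsto g^{D+w}(S)$ for fixed $S$, and integrate over $S$.
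\end{proof}

Since $g$ is local, $g^{D+v}=g$ when $v$ is large. This proves \eqref{eq:lambdalower} for $\rho\ge3$. For $\rho\le2$ the resistance is unbounded, and we need to insert the droplet at polynomial distance. For $v\in\Gamma$, let $\D^v_q(g)$ be the part of the sum $\D_q(g)$ coming from sites at distance at most $C_0$ from the line $v+\rr v_1$, where $C_0$ is a large constant.

\begin{prop}\label{prop:insert}
For every $v\in\Gamma$,
\[
\norm g^2\le2\norm{g^{D+v}}^2+Cq^{-4m}\D_q^v(g).
\]
\end{prop}

\begin{proof}
Let $u$ be a fixed multiple of $v_1$, large enough that the sets $D_n=D+v+nu$, $n\in\zz$, are disjoint. The variables $\omega_n=\One_{D_n\subseteq S}$ are independent, with mean $\pi=q^{|D|}\ge q^m$. We regard $\omega$ as a configuration of FA1f on $\zz$, in which $n$ is empty when $\omega_n=1$, and we estimate the Dirichlet form of
\[
\gamma(\omega)=\mu_q(g^2\mid\omega)^{1/2}.
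\]

Adding $D_n$ to $S$ turns the conditional law given $\omega_n=0$ into the conditional law given $\omega_n=1$. So by the triangle inequality in $L^2$,
\[
(1-\pi)(\partial_n\gamma)^2\le\mu_q\big((g^{D_n}-g)^2\,\big|\,(\omega_i)_{i\neq n}\big).
\]
For $n'=n\pm1$ this implies
\[
\pi(1-\pi)\,\mu_q\big(\omega_{n'}(\partial_n\gamma)^2\big)\le\pi^2\norm{g^{D_n\cup D_{n'}}-g^{D_{n'}}}^2 .
\]
Take a path of bounded length in $K$ from $D_{n'}$ to $D_n$, and add $D_{n'}$ to each of its sets. Since the constraints are monotone, after removing repetitions we get a path in $\G_{m+|D|}$ from $D_{n'}$ to $D_n\cup D_{n'}$. By \eqref{eq:edge}, the FA1f Dirichlet form of $\gamma$ is at most $C\pi q^{-m}\D_q^v(g)$. The bound on the gap of FA1f now gives
\[
\var(\gamma)\le C\pi^{-2}q^{-m}\D^v_q(g).
\]
Finally, $\mu_q(\gamma^2)=\norm g^2$ and $\mu_q(\gamma^2\mid\omega_0=1)=\norm{g^{D+v}}^2$. Hence $\mu_q(\gamma)\le\norm{g^{D+v}}+(\var(\gamma)/\pi)^{1/2}$, and
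\[
\norm g^2=\mu_q(\gamma)^2+\var(\gamma)\le2\norm{g^{D+v}}^2+3\var(\gamma)/\pi .\qedhere
\]
\end{proof}

Taking $v=0$ proves \eqref{eq:lambdalower} for $\rho=1$. For $\rho=2$, note that $\sum_j\D_q^{jv_2}(g)\le C\D_q(g)$, because $v_1$ and $v_2$ are linearly independent. So there is $1\le j\le q^{-3m}$ with $\D_q^{jv_2}(g)\le Cq^{3m}\D_q(g)$. The two propositions with $v=jv_2$ give $\norm g^2\le Cq^{-m}\log(1/q)\D_q(g)$. \qed

\subsection{Lower bound}\label{sec:lower}

A single test function will serve for all three time scales. By Bessel's inequality,
\[
qp\sum_x\mu_q(\partial_xf)^2\le\var_q(f)\le\D_q(f)/\gap(q).
\]
Next, apply \eqref{eq:mean} to the functions $f_{\{x\}}$ with $s=q/2$. By parts (3) and (5) of Proposition \ref{prop:decomposition},
\[
qp\sum_x\mu_q(\partial_xf)^2\le\ee_{q/2}(\tau_0)\,\D_q(f).
\]
Recall also that $1/\lambda(q)\ge\ee_q(\tau_0)$. It is therefore enough to find a nonconstant $f$ with
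\begin{equation}\label{eq:goal}
\D_q(f)\le C\varepsilon\,q^m\cdot qp\sum_x\mu_q(\partial_xf)^2,\qquad
\varepsilon=\begin{cases}1&\rho\ge3,\\1/\log R&\rho=2,\\1/R&\rho=1,\end{cases}
\end{equation}
where $R=1$ if $\rho\ge3$, and $R=\lceil q^{-1/(2d(m+1))}\rceil$ otherwise.

The function $f$ will count clusters of vacancies, in a way that cannot change unless $m+1$ vacancies are present. We first construct it on $\G_{m+1}$, where the only way for two distant parts to meet is for a droplet to approach a single vacancy.

\begin{claim}\label{claim:dichotomy}
Let $S_1\cup S_2$ be a $(2\ell+2r)$-split of a vertex $S$ of $\G_{m+1}$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Every set in the component of $S$ has the form $S_1'\cup S_2'$, where $S_i'$ is within $\ell$ of $S_i$ and connected to it in $\G_m$. In particular, the component is finite and contains no singleton.
\item[(ii)] The component of $S$ is infinite. Up to exchanging the parts, $S_1$ is a droplet and $S_2$ is connected in $\G_m$ to a singleton.
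\end{enumerate}
\end{claim}

\begin{proof}
Follow a path from $S$, and stop the first time that one of the parts is a droplet with $m$ elements. Before that time each part moves in $\G_{m-1}$ or in a finite component of $\G_m$. It thus stays within $\ell$ of its initial position, and Observation \ref{obs:split} keeps applying. If no path is ever stopped, (i) holds.

Otherwise, at the stopping time the other part is a singleton $\{y\}$. As $D$ runs over the component of the droplet in $\G_m$, the sets $D\cup\{y\}$ form an infinite connected subset of $\G_{m+1}$. So (ii) holds.
\end{proof}

Let $L=m(2\ell+2r)$. For a nonempty vertex $S$ of $\G_{m+1}$, let $\delta(S)$ be the least number of edges outside $\G_m$ on a path from $S$ to a set of diameter at most $L$. If there is no such path, $\delta(S)=\infty$. The function $\delta$ is translation invariant. It is constant on components of $\G_m$, and it changes by at most $1$ along an edge of $\G_{m+1}$.

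\begin{claim}\label{claim:count}
We have $\diam S\le C(1+\delta(S))$. Up to translation, there are at most $C(1+j)^\rho$ sets with $\delta(S)\le j$.
\end{claim}

\begin{proof}
One step changes the diameter by at most $r$. By Lemma \ref{lem:confinement}, a whole path in $\G_m$ changes it by at most $2\ell$. This proves the first statement.

For the second we may assume that $\diam S>L$. Take a path from a set of diameter at most $L$ to $S$, and let $S^0$ be the vertex following the last such set on the path. Then $L<\diam S^0\le L+r$. So up to translation there are boundedly many choices of $S^0$, and each has a $(2\ell+2r)$-split $S_1\cup S_2$. Case (i) of Claim \ref{claim:dichotomy} leaves boundedly many choices of $S$.

In case (ii), let $K_i$ be the component of $S_i$ in $\G_m$. All members of $K_1$ and $K_2$ have diameter at most $2\ell$. Between $S^0$ and $S$ the total diameter exceeds $L\ge4\ell+2r$, so the parts stay at distance greater than $2r$. Hence $S=S_1'\cup S_2'$ with $S_i'\in K_i$.

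If the second part never has $m$ elements along the path, it moves in $\G_{m-1}$, and there are boundedly many choices of $S_2'$. Otherwise the first part is a singleton at some time. Then $K_1$ and $K_2$ both contain singletons, so they are translates of each other and have the same group. After translating $S$ by an element of this group, there are again boundedly many choices of $S_2'$. In both situations $S_1'$ is a member of $K_1$ at distance at most $C(1+j)$ from $S_2'$, which leaves at most $C(1+j)^\rho$ choices.
\end{proof}

\begin{prop}\label{prop:F}
There is a translation invariant function $F$ on the vertices of $\G_{m+1}$, with $F(\emptyset)=0$ and $F(\{0\})=1$, such that:
\begin{enumerate}
\item $F$ is constant on components of $\G_m$.
\item $\sum_B\big(F(B\cup\{0\})-F(B)\big)^2\le C\varepsilon$, where the sum is over sets $B\not\ni0$ with $|B|=m$ and $c_0(B)=1$.
\item The coefficients defined by $F(S)=\sum_{A\subseteq S}\alpha(A)$ satisfy $|\alpha(A)|\le C$, and $\alpha(A)=0$ if $\diam A>CR$.
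\end{enumerate}
\end{prop}

\begin{proof}
Call a component of $\G_{m+1}$ \emph{special} if it is infinite or contains a singleton. On special components set
\[
F(S)=1+\psi(\delta(S)),\qquad
\psi(j)=\begin{cases}1\wedge\dfrac{\log(1+j)}{\log(1+R)}&\rho=2,\\[2mm]1\wedge(j/R)&\rho\neq2.\end{cases}
\]
Thus $F=1$ on droplets, and on sets connected to a singleton in $\G_m$. Put $F(\emptyset)=0$.

Each remaining component is finite, so no nonzero translation fixes it. In each of them choose a member $S^*$ of least cardinality, in a way that commutes with translations. By induction on $|S^*|$, let $F$ be equal to $\sum_{A\subsetneq S^*}\alpha(A)$ on the whole component. This sum involves only values of $F$ on sets smaller than $S^*$, which are already defined. By construction $\alpha(S^*)=0$. The same induction bounds $F$ and $\alpha$ by a constant depending only on $m$, and (1) is clear.

The sum in (2) counts each edge at most once up to translation. Only edges of special components contribute, and the degrees are bounded. So the sum is at most
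\[
C\sum_{S:\,\delta(S)<R}\big(\psi(\delta(S)+1)-\psi(\delta(S))\big)^2,
\]
with sets counted up to translation. For $\rho\neq2$, Claim \ref{claim:count} bounds this by $CR^{\rho-2}=C\varepsilon$. For $\rho=2$, the same claim shows that each dyadic range of $1+\delta(S)$ contributes at most $C/\log^2R$, and the total is at most $C/\log R$.

It remains to prove the second part of (3). By Claim \ref{claim:count} we can choose $R_1$ with $2\ell+2r\le R_1\le CR$ such that every set with an $R_1$-split has $\delta\ge R$. Let $R_k=R_{k-1}+2\ell$. We show by induction on $k\le m+1$ that $\alpha(S)=0$ whenever $|S|\le k$ and $S$ has an $R_k$-split $S_1\cup S_2$. For $k=1$ there is no such set.

By the induction hypothesis, $\alpha$ vanishes on the proper subsets of $S$ which meet both parts. Hence
\[
\alpha(S)=F(S)-F(S_1)-F(S_2).
\]
In case (ii) of Claim \ref{claim:dichotomy} the component is special, $F(S)=2$ and $F(S_1)=F(S_2)=1$. In case (i) it is not special, and its chosen member $S^*=S_1'\cup S_2'$ has at most $k$ elements, with the two parts at distance greater than $R_{k-1}$. Using $\alpha(S^*)=0$, the induction hypothesis and (1),
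\[
F(S)=F(S^*)=F(S_1')+F(S_2')=F(S_1)+F(S_2).
\]
In both cases $\alpha(S)=0$. Therefore $\alpha$ vanishes on sets of diameter greater than $mR_{m+1}$.
\end{proof}

We can now define the test function. For a large box $\Lambda$, let
\[
f(S)=\sum_{A\subseteq S\cap\Lambda,\ |A|\le m+1}\alpha(A).
\]
Choose $R'$ with $r\le R'\le CR$ such that $\alpha$ vanishes on sets of diameter greater than $R'$.

\begin{prop}
If $x$ is at distance greater than $R'$ from $\Lambda^c$, then
\[
\mu_q(\partial_xf)\ge\tfrac12,\qquad\mu_q\big(c_x(\partial_xf)^2\big)\le C\varepsilon q^m .
\]
\end{prop}

\begin{proof}
Both $c_x$ and $\partial_xf$ depend only on the set $B$ of empty sites other than $x$ at distance at most $R'$ from $x$. We have $\mu_q(|B|=n)\le(CqR^d)^n$ and $|\partial_xf|\le C2^{|B|}$. If $|B|\le m$, then
\[
\partial_xf=F(B\cup\{x\})-F(B).
\]
In particular $\partial_xf=1$ when $B=\emptyset$. So $|\mu_q(\partial_xf)-1|\le CqR^d$, which tends to $0$ with $q$.

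Suppose that $c_x=1$. If $|B|<m$, then $\partial_xf=0$ by part (1) of Proposition \ref{prop:F}. By part (2), the sets with $|B|=m$ contribute at most $C\varepsilon q^m$. The larger sets contribute at most
\[
C\sum_{n>m}(CqR^d)^n\le C(qR^d)^{m+1}\le Cq^{m+1/2}\le C\varepsilon q^m .\qedhere
\]
\end{proof}

For fixed $q$, the remaining sites contribute $o(|\Lambda|)$ to $\D_q(f)$ as $\Lambda$ grows. So \eqref{eq:goal} holds for large $\Lambda$, and the theorem is proved for $m<\infty$.

If $m=\infty$, we use Lemma \ref{lem:confinement} and the same construction with an arbitrary integer $k\ge2$ in place of $m$, and with $R=\varepsilon=1$ and $\psi(j)=1\wedge j$. There are no droplets, so case (ii) of Claim \ref{claim:dichotomy} never occurs, and the count in Claim \ref{claim:count} is bounded. We obtain $T(q)\ge c_kq^{-k}$ for every $k$. \qed

\section{Proof of Theorem \ref{thm:lsi}}

If $f$ is pinned on $A$, it is supported on an event of probability $p^{|A|}$. By Jensen's inequality,
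\[
\ent_{\mu_q}(f^2)\ge|A|\log(1/p)\,\mu_q(f^2)\ge q|A|\,\mu_q(f^2).
\]
Together with \eqref{eq:lambda}, this gives the lower bound.

For the upper bound we use the logarithmic Sobolev inequality for the Bernoulli product measure \cite{DSC},
\[
\ent_{\mu_q}(f^2)\le\frac{\log(p/q)}{p-q}\;qp\sum_x\mu_q\big((\partial_xf)^2\big).
\]
We may assume that $\Theta(s)<\infty$. Since $\theta\ge p$, parts (5), (1) and (3) of Proposition \ref{prop:decomposition} give, in this order,
\[
(q-s)\,p\sum_x\mu_q\big((\partial_xf)^2\big)\le\sum_A|A|\,\mu_s(f_A^2)\le\Theta(s)\sum_A\D_s(f_A)\le\frac sq\,\Theta(s)\,\D_q(f).
\]
The theorem follows by combining the last two displays. \qed

\begin{thebibliography}{99}

\bibitem{AdP} A. Asselah and P. Dai Pra, \emph{Quasi-stationary measures for conservative dynamics in the infinite lattice}, Ann. Probab. \textbf{29} (2001), 1733--1754.

\bibitem{CMRT} N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008), 459--504.

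\bibitem{CFYZ} X. Chen, W. Feng, Y. Yin and X. Zhang, \emph{Rapid mixing of Glauber dynamics via spectral independence for all degrees}, arXiv:2105.15005.

\bibitem{CE} Y. Chen and R. Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, arXiv:2203.04163.

\bibitem{CFM} P. Chleboun, A. Faggionato and F. Martinelli, \emph{Time scale separation and dynamic heterogeneity in the low temperature East model}, Comm. Math. Phys. \textbf{328} (2014), 955--993.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. \textbf{6} (1996), 695--750.

\bibitem{Ha} I. Hartarsky, \emph{$\mathcal U$-bootstrap percolation: critical probability, exponential decay and applications}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{57} (2021), 1255--1280.

\bibitem{HMT} I. Hartarsky, F. Martinelli and C. Toninelli, \emph{Coalescing and branching simple symmetric exclusion process}, Ann. Appl. Probab. \textbf{32} (2022), 2841--2859.

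\bibitem{HT} I. Hartarsky and C. Toninelli, \emph{Kinetically constrained models}, arXiv:2412.13634.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem{MaMT} L. Mar\^ech\'e, F. Martinelli and C. Toninelli, \emph{Exact asymptotics for Duarte and supercritical rooted kinetically constrained models}, Ann. Probab. \textbf{48} (2020), 317--342.

\bibitem{MMT} F. Martinelli, R. Morris and C. Toninelli, \emph{Universality results for kinetically constrained spin models in two dimensions}, Comm. Math. Phys. \textbf{369} (2019), 761--809.

\bibitem{Sh} A. Shapira, \emph{A note on the Fredrickson-Andersen one spin facilitated model in stationarity}, arXiv:2005.13327.

\bibitem{Sh2} A. Shapira, \emph{Kinetically constrained models with random constraints}, Ann. Appl. Probab. \textbf{30} (2020), 987--1006.

\end{thebibliography}
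\end{document}
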